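\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf Sphere Packings of Density $cn^22^{-n}$\\ in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that a lattice packing of $\R^n$ of density at least $cn^22^{-n}$, the
order attained in Klartag's existence theorem, can be found in expected time
$\exp(O(n(\log\log n)^2/\log n))$ by a randomized algorithm that never errs.
The packing can be decoded, up to twice the radius of its spheres, within the
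same time bound. We also obtain this density by a deterministic algorithm of
complexity $2^{O(n)}$. For comparison, the graph-theoretic construction of
Krivelevich, Litsyn, and Vardy has density $cn2^{-n}$ and complexity
$2^{O(n\log n)}$.
\end{abstract}

\section{Introduction}

Let $\Delta(\cP)$ be the proportion of space occupied by a packing $\cP$ of
congruent balls in $\R^n$, and let $\Delta_n$ be its supremum over all such
packings. Minkowski~\cite{Minkowski} proved that $\Delta_n\ge 2^{1-n}$.
Rogers~\cite{Rogers} gained a factor of order $n$, and
Venkatesh~\cite{Venkatesh} a further $\log\log n$ in infinitely many dimensions.
Campos, Jenssen, Michelen, and Sahasrabudhe~\cite{CJMS} reached
$cn\log n\cdot2^{-n}$, and Klartag~\cite{Klartag} reached $cn^22^{-n}$. The last
bound has since been multiplied by $\log\log n$, first along a sequence of
dimensions~\cite{AGZ} and then in all large dimensions~\cite{GGS}.

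These are existence theorems, and one would like to know how much work it takes
to produce a packing that is guaranteed to be this dense. The polynomial-time
constructions of Litsyn and Tsfasman~\cite{LT} are exponentially sparser than
$2^{-n}$. Krivelevich, Litsyn, and Vardy~\cite{KLV} used independent sets in
locally sparse graphs to construct packings of density $cn2^{-n}$ in time
$2^{O(n\log n)}$. The effective versions of the bounds of Rogers and Venkatesh,
due to Gaborit and Z\'emor~\cite{GZ} and Moustrou~\cite{Moustrou}, have
complexity of the same form. Klartag's random process can be simulated, but this
requires the short vectors of a random lattice, and the known methods for finding
them, or even for checking the minimum distance, take exponential time. We prove
that less than exponential time is enough. Throughout, logarithms are natural,
$n$ is sufficiently large, and
$$
E\ =\ \frac{n(\log\log n)^2}{\log n}.
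$$

\begin{theorem}\label{main}
There are an absolute constant $c>0$ and a randomized algorithm that, given $n$,
runs in expected time $e^{O(E)}=2^{o(n)}$ and always outputs the Gram matrix and
sphere radius of a lattice packing $\cP_n$ in $\R^n$ with
\begin{equation}\label{density}
\Delta(\cP_n)\ \ge\ c\,n^2\,2^{-n}.
\end{equation}
Using the data from the construction, the centers of $\cP_n$ lying within one
sphere diameter of a given point can be listed deterministically in time
$e^{O(E)}$. In addition, there is a deterministic algorithm that outputs a
lattice packing satisfying~\eqref{density} in time $2^{O(n)}$.
\end{theorem}

The deterministic statement improves both the density and the complexity
in~\cite{KLV}. We are not aware of an earlier subexponential construction
guaranteed to exceed $2^{-n}$ by an unbounded factor. The theorem has two
limitations. It does not improve the lower bound on $\Delta_n$ itself, as it lacks
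the factor $\log\log n$ of~\cite{GGS}. Also, we have not been able to remove the
one random choice from the subexponential algorithm.

Section~2 describes an explicit lattice whose points can be listed in any ball of
volume not much below its determinant. This is a tool for which we claim no
novelty of method, and on its own it only leads to density $2^{-n-o(n)}$. It
rests on interpolation with unknown derivatives, an idea from the recent list
decoders for Reed--Solomon codes~\cite{BCPZZ,Jeronimo}, together with the soft
multiplicities of Koetter and Vardy~\cite{KV} and the root finding of
Kopparty~\cite{Kopparty}. In Section~3 we remove the loss $2^{o(n)}$ entirely and
then gain the factor $n^2$, while keeping the ability to list. The gain comes
from Klartag's ellipsoid, which we steer by a potential function, in the spirit
of the deterministic version~\cite{LRR} of the Lovett--Meka walk~\cite{LM}.
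Section~4 gives the deterministic algorithm. Apart from classical facts, the only
result used without proof is Banaszczyk's tail bound~\cite{Banaszczyk}, in
Section~4.

We write $V_n$ for the volume of the unit ball and $\det L$ for the covolume of a
lattice~$L$. Bases, squared radii, and query points are rational, with
polynomially many bits. Other real quantities are needed only approximately, and
the inequalities that the algorithms test leave room for rounding.

\section{A decodable lattice near the Minkowski bound}

We begin with a soft-decision decoder for Reed--Solomon codes over a prime field.

\begin{lemma}\label{soft}
Let $p$ be a large prime, $\lambda=\log p$, and $1\le k\le p$. Let weights
$w(\alpha,y)\ge0$ be given for $\alpha,y\in\F_p$, with $\sum_y w(\alpha,y)\le1$
for each $\alpha$. All $f\in\F_p[X]$ of degree less than $k$ such that
\begin{equation}\label{likely}
\prod_{\alpha\in\F_p}w\bigl(\alpha,f(\alpha)\bigr)\ \ge\ p^{\,k-p}\lambda^{8p}
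\end{equation}
can be listed deterministically in time $e^{O(p)}$.
\end{lemma}

\begin{proof}
Put
$$
s=\lfloor p/\lambda^4\rfloor,\qquad M=\lceil s\lambda\rceil,\qquad W=sM,\qquad
\kappa=\frac{s}{5\lambda^3}.
$$
We find a differential equation of order at most $s$ satisfied by every such $f$,
and then solve it.

\smallskip\noindent\emph{Counting exponents.}
The \emph{weight} of $e\in\Z_{\ge0}^s$ is $\sum_j je_j$. Let $\nu(u)$ and $N(u)$
count the vectors of weight exactly $u$ and at most $u$. Exactly $\nu(u-ij)$
vectors of weight $u$ have $e_j\ge i$, so
$$
u\,\nu(u)\ =\ \sum_{j=1}^s\ \sum_{i\ge1}j\,\nu(u-ij).
$$
Since $\nu$ is nondecreasing, the inner sum lies between $N(u)-j\nu(u)$ and
$N(u-1)$. Hence $u\nu(u)\le sN(u-1)$ and $(u+s^2)\nu(u)\ge sN(u)$. Iterating these
two inequalities gives, for integers $u\ge0$,
\begin{equation}\label{growth}
N(W+u)\le e^{u/M}N(W),\qquad N(W-u)\le e^{-u/(M+s)}N(W).
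\end{equation}
For a uniformly chosen vector of weight at most $W$, the mean of $e_j$ is
$\sum_{i\ge1}N(W-ij)/N(W)\le(M+s)/j$. So the mean of $\sum_je_j$ is at most
$(M+s)\lambda\le M(\lambda+1)$. Call $e$ \emph{admissible} if its weight is at
most $W$ and $\sum_je_j\le M(\lambda+2)$. By Markov's inequality, at least
$N(W)/(\lambda+2)$ vectors are admissible.

\smallskip\noindent\emph{Interpolation.}
Consider the polynomials $Q$ over $\F_p$ spanned by the monomials
$$
X^aY_0^{e_0}Y_1^{e_1}\cdots Y_s^{e_s},\qquad a<pM,\quad e_0<M,\quad
(e_1,\dots,e_s)\text{ admissible}.
$$
They form a space of dimension at least $pM^2N(W)/(\lambda+2)$, and their total
degree in the $Y_j$ is at most $M(\lambda+3)<p$. Define the Hasse derivatives by
$f(X+Z)=\sum_jf^{[j]}(X)Z^j$, and put $Q[f]=Q(X,f,f^{[1]},\dots,f^{[s]})$. If
$\deg f<k$, then
\begin{equation}\label{degree}
\deg Q[f]\ <\ pM+kM(\lambda+3)\ \le\ M(k\lambda+4p)\ <\ p^2.
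\end{equation}

For each pair $(\alpha,y)$ choose an integer $\mu=\mu(\alpha,y)\ge0$ that is at
most $M\log\max\{1,\kappa w(\alpha,y)\}$ and within $2$ of this number. We
require $Q$ to become divisible by $Z^\mu$ in $\F_p[Z,U,Y_1,\dots,Y_s]$ after the
substitution
\begin{equation}\label{subst}
X=\alpha+Z,\qquad Y_0=y-\sum_{j=1}^s(-Z)^jY_j+Z^{s+1}U.
\end{equation}
In every monomial $Z^iU^bY_1^{e_1}\cdots Y_s^{e_s}$ that can arise, $b\le i/s$
and $e$ has weight at most $W+i$. If $\mu\ge1$, then $\mu\le M\lambda$ and
$e^{\mu/M}\le\kappa w(\alpha,y)$. By~\eqref{growth}, the number of linear
conditions imposed at $(\alpha,y)$ is therefore at most
$$
\mu\Bigl(\frac\mu s+1\Bigr)N(W+\mu)\ \le\
\frac{2M^2\lambda^2}{s}\,\kappa\,w(\alpha,y)N(W).
$$
The total is at most $2pM^2N(W)/(5\lambda)$, which is less than the dimension.
Linear algebra thus yields a nonzero $Q$ satisfying all the conditions, in time
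$p^{O(s)}$.

Now let $f$ satisfy~\eqref{likely}. With $Z=X-\alpha$ we have
$f(\alpha)=\sum_j(-Z)^jf^{[j]}(X)$. So~\eqref{subst} holds with $y=f(\alpha)$,
$Y_j=f^{[j]}$, and some $U\in\F_p[X]$, and $Q[f]$ vanishes at $\alpha$ to order
at least $\mu(\alpha,f(\alpha))$. As $\log\kappa\ge\lambda-7\log\lambda-2$, these
orders add up to at least
$$
M\sum_\alpha\log\bigl(\kappa w(\alpha,f(\alpha))\bigr)-2p
\ \ge\ M\bigl(k\lambda+p(\log\lambda-2)\bigr)-2p\ >\ M(k\lambda+4p).
$$
By~\eqref{degree}, $Q[f]=0$.

\smallskip\noindent\emph{Solving the equation.}
Let $Q_0=Q$, and let $Q_{i+1}=\partial Q_i/\partial Y_j$, where $j$ is the
largest index such that $Y_j$ occurs in $Q_i$. Degrees in the $Y_j$ are less than
$p$, so after fewer than $p$ steps we reach a nonzero polynomial in $X$ alone.
For each solution $f$ there is thus an $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$.
The bound~\eqref{degree} also holds for $Q_{i+1}$, so $Q_{i+1}[f](\xi)\ne0$ for
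some $\xi\in\F_{p^2}$. Write $f=\sum_{l<k}c_l(X-\xi)^l$. The value
$Q_{i+1}[f](\xi)$ depends only on $c_0,\dots,c_j$. For $j<l<k$, the coefficient of
$(X-\xi)^{l-j}$ in $Q_i[f]$ equals
$$
\binom lj\,Q_{i+1}[f](\xi)\,c_l\ +\ (\text{a polynomial in }c_0,\dots,c_{l-1}),
$$
and the binomial coefficient is nonzero because $l<p$. Hence $i$, $\xi$, and
$c_0,\dots,c_j$ determine the other coefficients one at a time. We try all
$p^{O(s)}$ choices. The total time is $p^{O(s)}\le e^{O(p)}$.
\end{proof}

We turn the code into a lattice by reading blocks of coordinates as digits.

\begin{lemma}\label{base}
One can compute a lattice $L_0$ and a radius $R\ge1$ with the following
properties.
\begin{enumerate}
\item[\rm(i)] $p\Z^n\subset L_0\subset\Z^n$ for some $p\le n$, and
$V_nR^n\ge e^{-O(E)}\det L_0$.
\item[\rm(ii)] Given $t\in\Q^n$, all $x\in L_0$ with $|x-t|\le R$ can be listed
deterministically in time $e^{O(E)}$.
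\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\lceil\log^2n\rceil$, let $m$ be the largest integer with
$B^m\le n/\log n$, and let $p$ be the largest prime not exceeding $n/m$. Then
$m\sim\log n/(2\log\log n)$ and $B^m\le p\le B^{m+2}$. The prime number theorem,
with its classical error term, gives $n-mp=O(n/\log^2n)$. Let $k=(p+1)/2$ and
$\lambda=\log p$, and note that $p\log\lambda=O(E)$.

Split $x\in\Z^n$ into $p$ blocks $x_\alpha\in\Z^m$, indexed by $\alpha\in\F_p$,
and $n-mp$ leftover coordinates. Put $\phi(z)=\sum_{i=1}^mz_iB^{i-1}\bmod p$ and
$$
L_0=\bigl\{x\in\Z^n:\ \phi(x_\alpha)=f(\alpha)\text{ for all }\alpha,
\text{ for some }f\in\F_p[X]\text{ with }\deg f<k\bigr\}.
$$
Then $\det L_0=p^{\,p-k}$. Choose integers $\sigma$ and $R^2$ with
$$
\sigma+1\le e^{-1/2}\bigl(p^{\,p-k}\lambda^{-8p}\bigr)^{1/n}\le\sigma+3,
\qquad \frac{n\sigma^2}{2\pi}-2\le R^2\le\frac{n\sigma^2}{2\pi}.
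$$
The estimates above give $\sigma\sim\sqrt{B/e}$. By Stirling's formula,
$$
V_nR^n\ \ge\ n^{-2}(\sqrt e\,\sigma)^n\ \ge\
n^{-2}(1+3/\sigma)^{-n}\lambda^{-8p}\det L_0,
$$
which proves (i).

Given $t$, define
$$
w(\alpha,y)=(\sigma+1)^{-m}\sum_z e^{-\pi|z-t_\alpha|^2/\sigma^2},
$$
where $z$ runs over the vectors of $\Z^m$ with $\phi(z)=y$ and
$\|z-t_\alpha\|_\infty\le R$. These weights are computed by $m$ convolutions on
$\F_p$. They satisfy $\sum_yw(\alpha,y)\le1$, because
$\sum_{j\in\Z}e^{-\pi(j-a)^2/\sigma^2}\le\sigma+1$ for every real $a$. If
$x\in L_0$ and $|x-t|\le R$, then the polynomial $f$ of $x$ satisfies
$$
\prod_\alpha w(\alpha,f(\alpha))\ \ge\ (\sigma+1)^{-n}e^{-n/2}\ \ge\
p^{\,k-p}\lambda^{8p}.
$$
So $f$ is among the $e^{O(p)}$ polynomials listed by Lemma~\ref{soft}.

To recover $x$ from $f$, write $x=x'+Bv$ with $v\in\Z^n$ and
$x'-t\in[-B/2,B/2)^n$. Then $|x_i-t_i|\ge B|v_i|/2$, so
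$\sum|v_i|\le\sum v_i^2\le4R^2/B^2\le n/B$. This leaves
$\exp(O(n\log B/B))$ possibilities for $v$. There are $B^{n-mp}$ possibilities
for the leftover coordinates of $x'$. Both numbers are $e^{O(E)}$. Finally, $f$
and $v$ determine $\phi(x'_\alpha)$, and this determines $x'_\alpha$: as $z$ runs
over a box with $B$ consecutive integers on each side, $\sum_iz_iB^{i-1}$ runs
over $B^m\le p$ consecutive integers. Trying all possibilities proves (ii).
\end{proof}

\section{Asymptotic improvement using a guided ellipsoid}

The source of the factor $n^2$ is as follows. Suppose that a lattice has about
$e^u$ vectors of length at most $r(1+u/n)$, for every $u\ge0$. Replace the
Euclidean form by $I+H$, where $H$ is a traceless symmetric matrix performing a
random walk. Scale time so that the quantity $u$ attached to a vector acquires
variance $t$ by time $t$. The covolume then shrinks like $e^{-t/2}$. Meanwhile
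about $e^{t/2}$ vectors come down to length $r$, and holding each of them there
uses up one of the roughly $n^2/2$ degrees of freedom. So the walk can continue
until $e^{t/2}$ has order $n^2$. This is Klartag's argument. We show that it
needs only one inequality about the starting lattice, which can be checked from
a list of short vectors, and that it needs no randomness.

Put $T=\lceil4\log n\rceil$ and $\eta=1/\lfloor n^{1/9}\rfloor$. From now on the
radii $r$ and $R$ are related by $r^2=(1-\eta)R^2$. Let $g$ be a standard normal
variable, and for $\theta\ge1$ let
$$
\psi(u,\theta)=\Pr\bigl[\sqrt\theta\,g>u\bigr],\qquad
G(u,\theta)=\int_1^\theta\psi(u,\theta')\,d\theta'.
$$
The heat equation $\psi_\theta=\psi_{uu}/2$ gives
$G_{uu}/2=\psi(u,\theta)-\psi(u,1)$. Hence, for $u\ge0$,
\begin{equation}\label{heat}
0\le\tfrac12G_{uu}(u,\theta)\le\psi(u,\theta),\qquad |G_{uuu}(u,\theta)|\le1.
\end{equation}
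For $\theta\le T+1$ we have
$$
\int_0^\infty\psi(u,\theta)e^{u+6u^2/n}\,du\ \le\
\Ex\,e^{\sqrt\theta g+6\theta g^2/n}\ \le\ 2e^{\theta/2},
$$
and integrating over $\theta$ yields
\begin{equation}\label{Gint}
\int_0^\infty G(u,T+1)\,e^{u+6u^2/n}\,du\ \le\ 4e^{(T+1)/2}\ \le\ 11n^2.
\end{equation}
Define
$$
b(x)=\frac n2\Bigl(1-\frac{r^2}{|x|^2}\Bigr),\qquad
h_r(x)=\begin{cases}
1&\text{if }|x|<r,\\
n^{-2}\,G\bigl(b(x),T+1\bigr)&\text{if }r\le|x|\le R,\\
0&\text{if }|x|>R.
\end{cases}
$$
This is a nonincreasing function of $|x|/r$. The set $\{b(x)\le u\}$ has volume
$V_nr^n(1-2u/n)^{-n/2}$, whose derivative is at most $2V_nr^ne^{u+2u^2/n}$ for
$0\le u\le n\eta/2$. Thus~\eqref{Gint} implies
\begin{equation}\label{hint}
\int_{\R^n}h_r(x)\,dx\ \le\ 23\,V_nr^n.
\end{equation}

\begin{lemma}\label{guide}
Suppose we are given $r$, a basis of a lattice $\Lambda\subset\Q^n$ of rank $n$,
the set $S_\Lambda$ of its nonzero vectors of length at most $R$, and a prime $q$
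such that
\begin{equation}\label{hyp}
S_\Lambda\cap q\Lambda=\varnothing\qquad\text{and}\qquad
\sum_{x\in S_\Lambda}h_r(x)\le q/2.
\end{equation}
In deterministic time polynomial in $n$, $q$, and $|S_\Lambda|$, one can find a
sublattice $L\subset\Lambda$ and a rational matrix $A\succeq(1-\eta)I$ such that
the balls of diameter $r$ about the points of $A^{1/2}L$ form a packing of
density at least
$$
c_0\,n^22^{-n}\cdot\frac{V_nr^n}{q\det\Lambda},
$$
where $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
\emph{The sublattice.}
This step is a standard sparsification (compare~\cite{DK}). A uniformly random
homomorphism $\Lambda\to\F_q$ vanishes at each $x\in S_\Lambda$ with probability
$1/q$. Fix its values on the basis vectors one at a time, each time minimizing
the conditional expectation of the sum of $h_r$ over the vectors of $S_\Lambda$
in the kernel. The conditional probabilities involved are $0$, $1$, or $1/q$, and
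are easy to compute. The resulting kernel $L$ satisfies
\begin{equation}\label{start}
\det L\le q\det\Lambda,\qquad \sum_{x\in S}h_r(x)<1,\qquad
\text{where }S=L\cap S_\Lambda.
\end{equation}
In particular $b(x)\ge0$ for all $x\in S$.

\smallskip\noindent\emph{The walk.}
We use the inner product $\langle H,H'\rangle=\tr HH'$ on symmetric matrices,
and $\|\cdot\|$ denotes the Frobenius norm. For $x\in S$ put
$$
u_x(H)=b(x)+\frac n2\cdot\frac{x^{\mathsf T}Hx}{|x|^2},
$$
so that $x^{\mathsf T}(I+H)x\ge r^2$ if and only if $u_x(H)\ge0$. Our potential is
$$
\Psi(H,t)=2t-\|H\|^2+\sqrt n\,\tr H^4
+\frac{28}{n^2}\sum_{x\in S}G\bigl(u_x(H),\,T+1-t\bigr).
$$
By~\eqref{start}, $\Psi(0,0)<28$. Let $\delta=n^{-3}(|S|+1)^{-1}$ and
$\tau=\delta^2/4$. Start with $H=0$ and $t=0$, and repeat the following step as
long as $t<T$ and $\|H\|^2<2T$.

Call $x\in S$ \emph{tight} if $u_x(H)\le1$, and let $K$ be the number of tight
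vectors. Let $\Pi$ be the orthogonal projection onto the space of traceless
symmetric $Z$ with $x^{\mathsf T}Zx=0$ for all tight $x$. This space has
dimension at least $n^2/2-K$. Let $F_{ij}$ be the symmetric matrix with
$\langle F_{ij},Y\rangle=Y_{ij}$ for all symmetric $Y$. Among the $2n^2$ matrices
$$
Z=\pm\delta\,\Pi F_{ij},\qquad 1\le i,j\le n,
$$
choose one that minimizes $\Psi(H+Z,t+\tau)$ to within $\delta^3$. Replace
$(H,t)$ by $(H+Z,t+\tau)$.

A step leaves $u_x$ unchanged if $x$ is tight, and otherwise changes it by at
most $n\delta/2<1$. So all the $u_x$ remain nonnegative. There are at most
$T/\tau$ steps, and each $Z$ is rational with polynomially many bits. The running
time is therefore as claimed.

\smallskip\noindent\emph{The potential stays bounded.}
We bound the change in $\Psi$ by averaging over the $2n^2$ choices of $Z$. The
distribution of $Z$ is symmetric, with covariance operator $\delta^2\Pi/n^2$.
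Thus $\Ex\|Z\|^2\ge\tau(2-4K/n^2)$, and the term $2t-\|H\|^2$ increases on
average by at most $4\tau K/n^2$.

Write $\theta=T+1-t$. For a tight $x$, the term $G(u_x,\theta)$ decreases by at
least $\tau\psi(1,1)>\tau/7$. So the tight vectors together lower $\Psi$ by at
least $4\tau K/n^2$, which cancels the previous increase.

For any other $x$, the increment $\zeta$ of $u=u_x$ has mean zero and variance at
most $\tau$. By Taylor's formula, \eqref{heat}, and the monotonicity of
$\psi(u,\cdot)$,
$$
\Ex\,G(u+\zeta,\theta-\tau)\ \le\
G(u,\theta-\tau)+\tau\psi(u,\theta-\tau)+(n\delta)^3\ \le\
G(u,\theta)+(n\delta)^3.
$$
These vectors add at most $28n|S|\delta^3\le112\tau/n^2$ to $\Psi$.

Finally, the covariance of $Z$ is dominated by that of $\pm\delta F_{ij}$, and the
average of $F_{ij}^2$ is $\frac{n+1}{2n^2}I$. Hence
$\Ex\|HZ\|^2\le\delta^2\|H\|^2/n$, and
\begin{align*}
\Ex\tr(H+Z)^4-\tr H^4
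&=\Ex\bigl[4\tr H^2Z^2+2\tr HZHZ+\tr Z^4\bigr]\\
&\le6\,\Ex\|HZ\|^2+\delta^4\ \le\ \frac{48\tau T}{n}+\delta^4.
\end{align*}
Altogether, a step raises $\Psi$ by at most $O(\tau T/\sqrt n)$. The total
increase is $O(T^2/\sqrt n)$, so $\Psi\le29$ throughout.

\smallskip\noindent\emph{The final form.}
The walk stops either with $\|H\|^2\ge2T$ or with $t=T$. The last two terms of
$\Psi$ are nonnegative, so in both cases
$$
2T-29\le\|H\|^2\le2T+1,\qquad \tr H^4\le\frac{2T+30}{\sqrt n}.
$$
The second inequality puts all eigenvalues of $H$ in $[-\eta,\eta]$. Therefore
$x^{\mathsf T}(I+H)x\ge r^2$ also holds when $|x|>R$, and so it holds for every
nonzero $x\in L$. Since $\tr H=0$ and $\log(1+z)\le z-z^2/2+z^3/3$,
$$
\log\det(I+H)\ \le\ -\tfrac12\|H\|^2+\eta\|H\|^2\ \le\ -T+15.
$$
To obtain a matrix of polynomial bit length, round the entries of $I+H$ to
multiples of $n^{-3}$ and add $n^{-2}I$. The result $A$ satisfies
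$I+H\preceq A\preceq I+H+2n^{-2}I$, so $\det A\le2e^{15}n^{-4}$. The lattice
$A^{1/2}L$ has minimum distance at least $r$ and covolume
$O(n^{-2}q\det\Lambda)$. A ball of diameter $r$ has volume $2^{-n}V_nr^n$, and
the lemma follows.
\end{proof}

We can now prove the first part of Theorem~\ref{main}. Take $L_0$ and $R$ from
Lemma~\ref{base}. The sum of $h_r$ over $L_0$ may exceed what volume predicts by a
factor $e^{O(E)}$, which would swamp the gain of Lemma~\ref{guide}. We dilute this
excess by adding random cosets. Each of them is as easy to list as $L_0$ itself.

Put $v=V_nr^n/\det L_0$. Since $(1-\eta)^{n/2}\ge e^{-O(n^{8/9})}$, there is an
integer $\beta$ with $e^E\le\beta\le e^{O(E)}$ that bounds both $1/v$ and the
number of points of $L_0$ in any ball of radius $R$. Averaging over the center of
the ball shows that $v\le\beta$ as well. Find primes $P$ and $q$ with
$$
\beta^2\le P\le2\beta^2,\qquad 200Pv\le q\le800Pv.
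$$
Then $Pv\ge\beta$, and $2R<q\le e^{O(E)}$. Choose $z$ uniformly in
$P^{-1}L_0/L_0$ and set
$$
\Lambda=L_0+\Z z=\bigcup_{j=0}^{P-1}(L_0+jz).
$$

Because $p\Z^n\subset L_0$, the Voronoi cell of $P^{-1}L_0$ lies within distance
$d=p\sqrt n/P$ of the origin. So $P^{-1}L_0$ has at most
$P^nV_n(\rho+d)^n/\det L_0$ points of length at most $\rho$. For $0<j<P$ the
coset $jz$ is uniformly distributed, and hence
\begin{equation}\label{cosets}
\Ex\sum_{j=1}^{P-1}\#\{x\in L_0+jz:\ |x|\le\rho\}\ \le\
\frac{P\,V_n(\rho+d)^n}{\det L_0}.
\end{equation}

For $\rho=1/2$ the right-hand side is at most $PV_n=o(1)$. So, with probability
$1-o(1)$, none of these cosets has a point of length at most $1/2$. In that case
$z\notin L_0$, so that $\det\Lambda=\det L_0/P$. Moreover, as $L_0\subset\Z^n$,
all nonzero vectors of $q\Lambda$ are longer than $q/2>R$.

For $\rho\ge r$ we have $(\rho+d)^n\le2\rho^n$. The function $h_r$ is a mixture of
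indicator functions of balls of radius at least $r$. By \eqref{hint} and
\eqref{cosets}, its expected sum over the cosets with $0<j<P$ is at most $46Pv$.
Its sum over $L_0$ is at most $\beta\le Pv$. So with probability at least $1/2$,
$$
\sum_{x\in S_\Lambda}h_r(x)\ \le\ 93Pv\ <\ q/2.
$$

Thus $z\notin L_0$ and~\eqref{hyp} both hold with probability at least
$1/2-o(1)$. We compute $S_\Lambda$ by $P$ applications of Lemma~\ref{base}(ii),
test these conditions, and draw $z$ again if they fail. The expected number of
draws is bounded, and each costs $e^{O(E)}$. We then apply Lemma~\ref{guide}, also
at cost $e^{O(E)}$. Since
$$
\frac{V_nr^n}{q\det\Lambda}=\frac{Pv}{q}\ \ge\ \frac1{800},
$$
the packing obtained satisfies~\eqref{density}.

As for decoding, if $x\in L$ and $|A^{1/2}(x-t)|\le r$, then $|x-t|\le R$,
because $A\succeq(1-\eta)I$. So all such $x$ are found by listing the points of
the $P$ cosets of $L_0$ within distance $R$ of $t$. This takes time $e^{O(E)}$.

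\section{A deterministic construction}

The only random choice above was that of $z$. If time $2^{O(n)}$ is allowed, we
can instead apply Lemma~\ref{guide} to a lattice so fine that its points are
counted correctly by volume.

Write $n$ as a sum of integers $m$ between $\sqrt n$ and $2\sqrt n$. For each
summand choose a prime $\ell\in[m,2m]$. Starting from $\Gamma_0=\ell\Z^m$, adjoin
vectors of $\Z^m$ to $\Gamma_0$ for as long as the minimum distance can be kept at
least $m$. This takes time $m^{O(m)}$. At the end, every $y\in\Z^m$ has a multiple
$jy$, with $0<j<\ell$, congruent modulo $\Gamma_0$ to an integer vector of length
less than $m$. Hence
$$
\det\Gamma_0\ \le\ \ell\cdot\#\{y\in\Z^m:|y|<m\}\ \le\ 2^{O(m)}m^{m/2}.
$$
The lattice $\Gamma=\Gamma_0/\lfloor\sqrt m\rfloor$ has minimum distance at least
$\sqrt m$, and $1\le\det\Gamma\le2^{O(m)}$, the lower bound being Minkowski's
convex body theorem. By~\cite[Lemma~1.5]{Banaszczyk}, in any lattice of rank $m$
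the vectors of length at least $\sqrt m$ carry at most a fraction $2^{-m}$ of the
sum of $e^{-\pi|y|^2}$. So $\sum_{y\in\Gamma}e^{-\pi|y|^2}\le1+2^{1-m}$.

Let $\Lambda\subset\Q^n$ be the orthogonal sum of the dual lattices $\Gamma^*$.
Then $2^{-O(n)}\le\det\Lambda\le1$. Since $\Gamma^*\subset\ell^{-1}\Z^m$, the
minimum distance of $\Lambda$ is at least $1/n$. Poisson summation gives
\begin{equation}\label{gauss}
\sum_{x\in\Lambda}e^{-\pi|x|^2}\ \le\ \frac{2}{\det\Lambda}.
\end{equation}

To pass from the Gaussian to $h_r$ with only a constant loss, we average over
$a=r^2$ in the interval $J=[\,n/(2\pi),\ n/(2\pi)+\sqrt n\,]$. We claim that, for
$x\ne0$,
\begin{equation}\label{average}
\int_Jh_{\sqrt a}(x)\,e^{-\pi a}\,da\ =\ O\bigl(e^{-\pi|x|^2}\bigr).
\end{equation}
The range $a>|x|^2$ contributes at most $e^{-\pi|x|^2}/\pi$. In the rest of the
support, substitute $u=\frac n2(1-a/|x|^2)\in[0,n\eta/2]$. There $|da|\le|du|$ and
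$$
\pi(|x|^2-a)=\frac{2\pi a}{n}\cdot\frac{u}{1-2u/n}
\le u\Bigl(1+\frac7{\sqrt n}\Bigr)\Bigl(1+\frac{4u}n\Bigr)
\le u+\frac{6u^2}{n}+13,
$$
so \eqref{average} follows from~\eqref{Gint}. On the other hand, Stirling's formula
shows that $\int_JV_na^{n/2}e^{-\pi a}\,da$ is bounded below by a positive
constant. Summing~\eqref{average} over $\Lambda$ and using~\eqref{gauss}, we find
an $r$ with $r^2\in J$ such that
\begin{equation}\label{goodr}
\sum_{x\in\Lambda\setminus\{0\}}h_r(x)\ \le\ C\,\frac{V_nr^n}{\det\Lambda},
\end{equation}
where $C\ge1$ is an absolute constant. Rounding $r^2$ down to an integer does not
increase the left-hand side, and changes $r^n$ by a bounded factor. After
enlarging $C$, we can therefore find a suitable $r$ by trying $O(\sqrt n)$ integer
values of $r^2$.

For each of these values, \eqref{gauss} gives
$|S_\Lambda|\le2e^{\pi R^2}/\det\Lambda=2^{O(n)}$. To list $S_\Lambda$, first list
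the $n^{O(\sqrt n)}$ vectors of length at most $R$ in each block, and then join
blocks one at a time, discarding partial vectors longer than $R$. A surviving
partial vector, padded with zeros, lies in $S_\Lambda\cup\{0\}$, so this takes
time $2^{O(n)}$.

Finally, choose a prime $q$ between $2$ and $8$ times the right-hand side
of~\eqref{goodr}. Then $e^{n/3}\le q\le2^{O(n)}$. In particular $q/n>R$, so both
conditions in~\eqref{hyp} hold. Lemma~\ref{guide} now yields, in time $2^{O(n)}$,
a lattice packing of density at least $c_0n^22^{-n}/(8C)$. All the assertions of
Theorem~\ref{main} are proved.

\begin{thebibliography}{99}\small

\bibitem{AGZ} E.\,B.~Abuya, N.~Gargava, and Y.~Zhao, Stochastically evolving
ellipsoids with symmetries, arXiv:2606.05105.

\bibitem{Banaszczyk} W.~Banaszczyk, New bounds in some transference theorems in
the geometry of numbers, \emph{Math. Ann.} {\bf 296} (1993), 625--635.

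\bibitem{BCPZZ} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.\,Z.~Zheng,
Algorithmic list decoding of Reed--Solomon codes up to capacity in the low-rate
regime, preprint, 2026 (cited from memory).

\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen, and J.~Sahasrabudhe, A new
lower bound for sphere packing, arXiv:2312.10026.

\bibitem{DK} D.~Dadush and G.~Kun, Lattice sparsification and the approximate
closest vector problem, \emph{Theory Comput.} {\bf 12} (2016), no.~2, 1--34.

\bibitem{GZ} P.~Gaborit and G.~Z\'emor, On the construction of dense lattices
with a given automorphisms group, \emph{Ann. Inst. Fourier} {\bf 57} (2007),
1051--1062.

\bibitem{GGS} N.~Gargava, M.~Gr\"obner, and M.~Simkin, A cyclotomic gluing
construction for lattice sphere packings, arXiv:2610.12619.

\bibitem{Jeronimo} F.\,G.~Jeronimo, Algorithmic list decoding at capacity and
optimal proximity gaps for Reed--Solomon codes, preprint, 2026 (cited from
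memory).

\bibitem{Klartag} B.~Klartag, Lattice packing of spheres in high dimensions using
a stochastically evolving ellipsoid, arXiv:2504.05042.

\bibitem{KV} R.~Koetter and A.~Vardy, Algebraic soft-decision decoding of
Reed--Solomon codes, \emph{IEEE Trans. Inform. Theory} {\bf 49} (2003),
2809--2825.

\bibitem{Kopparty} S.~Kopparty, List-decoding multiplicity codes, \emph{Theory
Comput.} {\bf 11} (2015), 149--182.

\bibitem{KLV} M.~Krivelevich, S.~Litsyn, and A.~Vardy, A lower bound on the
density of sphere packings via graph theory, \emph{Int. Math. Res. Not.} (2004),
no.~43, 2271--2279.

\bibitem{LRR} A.~Levy, H.~Ramadas, and T.~Rothvoss, Deterministic discrepancy
minimization via the multiplicative weight update method, \emph{Proc. IPCO}
(2017), 380--391.

\bibitem{LT} S.\,N.~Litsyn and M.\,A.~Tsfasman, Constructive high-dimensional
sphere packings, \emph{Duke Math. J.} {\bf 54} (1987), 147--161.

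\bibitem{LM} S.~Lovett and R.~Meka, Constructive discrepancy minimization by
walking on the edges, \emph{SIAM J. Comput.} {\bf 44} (2015), 1573--1582.

\bibitem{Minkowski} H.~Minkowski, Diskontinuit\"atsbereich f\"ur arithmetische
\"Aquivalenz, \emph{J. Reine Angew. Math.} {\bf 129} (1905), 220--274.

\bibitem{Moustrou} P.~Moustrou, On the density of cyclotomic lattices constructed
from codes, \emph{Int. J. Number Theory} {\bf 13} (2017), 1261--1274.

\bibitem{Rogers} C.\,A.~Rogers, Existence theorems in the geometry of numbers,
\emph{Ann. of Math.} {\bf 48} (1947), 994--1002.

\bibitem{Venkatesh} A.~Venkatesh, A note on sphere packings in high dimension,
\emph{Int. Math. Res. Not.} (2013), no.~7, 1628--1642.

\end{thebibliography}

\end{document}
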